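# Absolute purity for the motivic sphere spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Déglise's absolute purity conjecture: the motivic sphere spectrum satisfies purity for every closed immersion of regular noetherian schemes. No prime is inverted. Purity follows for all cellular spectra, including algebraic cobordism and motivic cohomology. As an application, the Chow groups of a finite-dimensional regular scheme carry an integral intersection product.

## 1. Introduction

Let $i:Z\to X$ be a closed immersion of regular noetherian schemes with normal bundle $N$. For $E\in \mathrm{SH}(X)$, Déglise, Jin and Khan [DJK] construct a purity map
$$\mathfrak p_i:\Sigma^{-N}i^*E\longrightarrow i^!E .$$
Déglise conjectured that algebraic cobordism and the sphere spectrum are absolutely pure [Dé], meaning that this map is always an equivalence for them.

**Theorem A.** *For every closed immersion $i:Z\to X$ of regular noetherian schemes, the map $\mathfrak p_i:\Sigma^{-N}\mathbf 1_Z\to i^!\mathbf 1_X$ is an equivalence in $\mathrm{SH}(Z)$.*

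**Corollary B.** *Let $f:Y\to X$ be a smoothable morphism of regular noetherian schemes, with virtual tangent bundle $T_f$. Then $\Sigma^{T_f}f^*E\simeq f^!E$ for every $E$ in the localizing subcategory of $\mathrm{SH}(X)$ generated by dualizable objects. This includes all cellular spectra, in particular $\mathrm{MGL}$ and $H\mathbb Z$.*

**Corollary C.** *Let $X$ be a regular noetherian scheme of finite dimension and $Z\subset X$ a closed subset. Then $H^{2n,n}_Z(X,\mathbb Z)\cong \mathrm{CH}^n_Z(X)$. Hence the Chow groups of such schemes have pullbacks along arbitrary morphisms and associative, commutative products*
$$\mathrm{CH}^a_Z(X)\otimes \mathrm{CH}^b_W(X)\to \mathrm{CH}^{a+b}_{Z\cap W}(X).$$
*On proper intersections the product is given by Serre's Tor formula.*

### Previous results

For étale cohomology, absolute purity is Gabber's theorem [Fu]. In motivic homotopy theory it was known in the following cases.

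- For smooth pairs (Morel–Voevodsky), and hence in equal characteristic.
- For $\mathrm{KGL}$ and rational motives [CD], and for the rational sphere [DFJK].
- For $H\mathbb Z$ over Dedekind schemes [Sp].
- For hermitian $K$-theory $\mathrm{KQ}$ [CHN]. Kumar and Röndigs proved that $\mathrm{KQ}$ is cellular [KR]. Building on these results, Röndigs proved purity for $\mathbf 1[\eta^{-1}]$ over discrete valuation rings [Rö].
- Away from the residue characteristics, by recent work of Jin [Jin].

To my knowledge, the $p$-primary part was open at general ramified points of residue characteristic $p$, even for $H\mathbb Z$. The product in Corollary C was constructed with rational coefficients by Gillet and Soulé [GS].

Of these purity results, the proof of Theorem A uses only the one for smooth pairs. It also does not use the integral Hopkins–Morel isomorphism of Bachmann and Hopkins [BH], and it gives a new proof of that theorem (Remark 7.1).

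### Method

We reduce to a regular divisor $t=0$ in a ring $A$ in which $t^2$ divides $p$. Then $A/t^2$ also lifts to a ring of characteristic $p$, where purity is known. Let $j$ be the inclusion of the locus $t\ne0$. We compare $i^*j_*\mathbf 1$ for the two lifts, using two ingredients.

The first is a rigidity theorem (§4), which replaces resolution of singularities. A nonzero obstruction class stays nonzero on a tube around some valuation. Tubes are again smooth in an absolute sense, so the step can be repeated. The limit is essentially a valuation ring, where the obstruction vanishes by construction.

The second (§5) is that $i^*j_*\mathbf 1$ is the sphere spectrum of a homotopy theory in which blow-ups supported on $t=0$ are inverted.

Several ideas come from earlier work. Comparison through a common quotient goes back to close local fields [De] and tilting [Sch]. Tilting was applied to étale purity in [ČS] and to rational motives in [Ve]. Our tubes are modelled on those of Abbes and Saito [AS]. The link between $i^*j_*$ and rigid motives appears, under additional hypotheses, in [Ay] and [AGV].

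**Conventions.** We use localization, smooth and proper base change, and continuity for $\mathrm{SH}$ [CD]. We write $\Gamma(X,E)$ for the mapping spectrum from $\mathbf 1_X$ to $E$. A spectrum is *$n$-truncated* if $\pi_i=0$ for $i>n$, and *$n$-connective* if $\pi_i=0$ for $i<n$. Tor-amplitude is homological.

## 2. Test rings and sheaves

Fix a prime $p$, and put
$$\Lambda=\mathbb Z[t,u]/(p-ut^2),\qquad k=\mathbb F_p[t]/(t^2).$$
For a $\Lambda$-algebra $A$, write $\bar A=A/t^2A$. This is a $k$-algebra, and it is flat over $k$ if $A$ is $t$-torsion-free.

A *test ring* is a henselian local $\Lambda$-algebra $V$ such that $t$ is a nonzerodivisor and a nonunit, and every finitely generated ideal containing a power of $t$ is principal. A *test quotient* is a $k$-algebra isomorphic to $\bar V$ for some test ring $V$.

**Lemma 2.1.** *Let $V$ be a test ring and $I=\bigcap_m t^mV$.*

1. *The elements outside $I$ are exactly the divisors of powers of $t$. The ring $V/I$ is a valuation ring with fraction field $(V/I)[1/t]$.*
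2. *If $a\notin I$, then $V[1/a]$ is henselian local. If all powers of $a$ divide $t$, it is a test ring. Moreover $\mathbb P^1(V)=\mathbb P^1(V[1/t])$.*
3. *Let $A$ be a $t$-torsion-free $\Lambda$-algebra such that $\bar A$ is a filtered colimit of test quotients. Then the henselization of $A$ along $t$ is a test ring.*

*Proof.* In a local ring, a principal ideal $(b,c)$ is generated by $b$ or by $c$. So a divisor of a power of $t$ is comparable, under divisibility, with every element of $V$. Since $t^m\notin t^{m+1}V$, this proves (1).

For (2), assume that $a$ is a nonunit. Comparability shows that $V[1/a]$ is local with maximal ideal $\bigcap_m a^mV$. This is also a proper ideal of $V$. Whether a pair is henselian depends only on the ideal as a nonunital ring [Ga], so $V[1/a]$ is henselian.

If all powers of $a$ divide $t$, then $t$ divides no power of $a$, since otherwise $t^2\mid t$. Hence $V[1/a]$ is a test ring. Finally, every element of the local ring $V[1/t]$ lies in $V$ or is the inverse of an element of $V$. This gives the claim about $\mathbb P^1$.

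For (3), replace $A$ by its henselization. The ring $\bar A$ is henselian local and any two of its elements are comparable, because these properties pass to filtered colimits. Thus $A$ is henselian local.

A finitely generated ideal containing a power of $t$ has the form $t^r\mathfrak b$, with $\mathfrak b$ finitely generated and $\mathfrak b\not\subset(t)$. Choose $b\in\mathfrak b$ generating $\mathfrak b\bar A$. Since $b\notin(t)$, we have $t\in(b,t^2)$, and so $t\in(b)$. Therefore $\mathfrak b\subset(b,t^2)=(b)$. ∎

A *presheaf over* a ring $A$ is a functor from $A$-algebras to spectra that preserves filtered colimits. Equivalently, it is a functor on finitely presented $A$-algebras. We work in two settings.

- Upstairs, $A$ is a $\Lambda$-algebra, and its *points* are the $A$-algebras that are test rings.
- Downstairs, $A$ is a $k$-algebra, and its *points* are the $A$-algebras that are test quotients.

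The *stalks* of a presheaf are its values on points. A presheaf $F$ is a *sheaf* if $\operatorname{map}(N,F)=0$ whenever all stalks of $N$ vanish. It is *bounded* if, for some $n$, all its values are $n$-truncated. For a set-valued functor $Y$, put $F(Y)=\operatorname{map}(\Sigma^\infty_+Y,F)$.

**Lemma 2.2.** *In either setting, let $F$ be a sheaf over $A$.*

1. *If the stalks of $F$ are $n$-truncated, then $F$ is $n$-truncated, and every nonzero element of $\pi_nF(A)$ is nonzero at some point.*
2. *If $F$ is bounded, its restriction to any $A$-algebra $A'$ is a sheaf over $A'$.*

*Proof.* (1) The presheaf $\tau_{>n}F$ has zero stalks, so its map to $F$ is null. Hence $F$ is $n$-truncated. On finitely presented algebras, let $N\subset\pi_nF$ consist of the sections vanishing at all points. The map $\Sigma^nN\to F$ is null for the same reason, so $N=0$.

(2) Call a finite family of finitely presented maps $B\to B_i$ a *cover* if every point of $B$ factors through some $B_i$. Test rings and test quotients are closed under ultraproducts. Łoś's theorem therefore gives two facts.

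- Any family of finitely presented maps through which all points factor contains a cover. Otherwise, choose a point missing each finite subfamily and take an ultraproduct.
- A cover of a filtered colimit $\operatorname{colim}B_\lambda$ comes from a cover of some $B_\lambda$. Otherwise, descend the family, choose a point missing it at each stage, and take an ultraproduct.

Covers define a topology on finitely presented $A$-algebras. By the first fact, a presheaf has zero stalks exactly when its homotopy sheaves vanish in this topology. So a bounded presheaf is a sheaf exactly when it satisfies Čech descent for covers of finitely presented algebras.

Totalizations commute with filtered colimits of $n$-truncated spectra. By the second fact, $F$ therefore satisfies descent for covers of all $A$-algebras. This proves (2). ∎

We will also use the following observation. Suppose that $\mathbb G_a^r$ acts on $Y$, and that $Y\to Y'$ is an invariant map which on each stalk is the quotient by a free action. Then
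$$|Y\times(\mathbb G_a^r)^\bullet|\longrightarrow Y'\quad\text{is an equivalence on stalks.}\tag{2.1}$$

An *admissible blow-up* is the blow-up of a finitely generated ideal containing a power of $t$. Call an upstairs presheaf *analytic* if it is a Nisnevich sheaf, vanishes where $t$ is invertible, and inverts admissible blow-ups. Here Nisnevich sheaves are extended to qcqs schemes by descent. Over $\Lambda$, noetherian approximation shows that these conditions need only be checked on schemes of finite type.

**Lemma 2.3.** *Let $F$ be an analytic presheaf over $A$ with $n$-connective stalks. Then $F(A)$ is $(n-d)$-connective in each of the following cases:*

1. *$A[1/t]$ is a finitely generated ring of dimension at most $d$;*
2. *$A=V[x]$ for a test ring $V$ with $\dim V/t=0$, and $d=1$.*

*Proof.* Let $X'$ run through the cofiltered system of admissible blow-ups of $\operatorname{Spec}A$. Let $X'_0$ be the locus $t=0$. We first check that $\dim X'_0\le d$.

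In case (1), a chart of $X'$ is a $t$-torsion-free ring $B$. It is a filtered union of finitely generated rings $B_\lambda$ with $B_\lambda[1/t]=B[1/t]$, and these have dimension at most $d$.

In case (2), the ideal $I\subset V$ is $t$-divisible, so $X'\otimes_VV/I$ is $t$-torsion-free. It is therefore flat and of finite type over the valuation ring $V/I$, with generic fibre $\mathbb A^1$. So its closed fibre has dimension at most one. That fibre has the same underlying space as $X'_0$.

The restriction of $F$ to $X'_{\rm Nis}$ is supported on $X'_0$. The colimit of these restrictions is a sheaf $\widetilde F$ on the limit of the $\infty$-topoi $(X'_0)_{\rm Nis}$. Its global sections are $\operatorname{colim}F(X')=F(A)$.

The Nisnevich topos of a qcqs scheme of dimension at most $d$ has homotopy dimension at most $d$, and this bound passes to such cofiltered limits [CM, §3]. The same holds locally. Thus the limit topos is hypercomplete, and it has enough points by Deligne's theorem. It remains to show that the stalks of $\widetilde F$ are $n$-connective.

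These stalks are the spectra $F(W)$, where $W$ is henselian local, $t\in\mathfrak m_W$, and $W$ is ind-étale over a local ring $W_0$ of $\lim X'$. In $W_0$, every finitely generated ideal containing a power of $t$ is invertible. As in Lemma 2.1(1), $W_0/\bigcap_m t^mW_0$ is a valuation ring. Local ind-étale algebras over valuation rings are valuation rings. So $\bar W$ is a test quotient, and $W$ is a test ring by Lemma 2.1(3). ∎

**Corollary 2.4.** *Over $\Lambda$, the sheaves are exactly the analytic presheaves. They are closed under filtered colimits, and sheafification $F\to F^\sharp$ preserves stalks. For a sheaf $F$, the sheaf $F_{\le n}=(\tau_{\le n}F)^\sharp$ is the universal $n$-truncated sheaf under $F$, and*
$$F(B)\simeq\lim_n F_{\le n}(B)\qquad\text{for $B$ of finite type.}$$

*Proof.* Analytic presheaves are the local objects for a set of maps, and these maps are equivalences on stalks. For blow-ups, this holds because the centre becomes invertible in a test ring. So sheaves are analytic, and the localization $F\to F^\sharp$ onto analytic presheaves preserves stalks.

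If $N$ has zero stalks, then $N^\sharp=0$ by Lemma 2.3(1). So analytic presheaves are sheaves. Analyticity is a finite limit condition, so it is preserved by filtered colimits. The last assertions follow from Lemma 2.2(1), and from Lemma 2.3(1) applied to the fibre of $F\to F_{\le n}$. ∎

## 3. Absolute smoothness and tubes

Let $R$ be a flat $k$-algebra and $R_0=R/t$. Then $tR\cong R_0$. Define a connective complex of $R_0$-modules by
$$\mathcal L_R=\operatorname{fib}\bigl(L_{R_0/\mathbb F_p}\to\tau_{\le1}L_{R_0/R}=R_0[1]\bigr).$$
A map $R\to R'$ of flat $k$-algebras gives a cofibre sequence
$$\mathcal L_R\otimes^L_{R_0}R'_0\to\mathcal L_{R'}\to L_{R'/R}\otimes^L_{R'}R'_0.\tag{3.1}$$

Call $R$ *absolutely smooth* if $\mathcal L_R$ is a flat module in degree zero. Call a $\Lambda$-algebra $A$ *absolutely smooth* if it is $t$-torsion-free and $\bar A$ is absolutely smooth. This condition is analogous to Saito's regularity criterion by Frobenius–Witt differentials [Sa].

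**Lemma 3.1.**

1. *The ring $k$ is absolutely smooth. So is every ind-smooth algebra over an absolutely smooth $k$-algebra.*
2. *For every map $R\to R'$ of absolutely smooth $k$-algebras, $L_{R'/R}$ has Tor-amplitude in $[0,1]$.*
3. *Test quotients are absolutely smooth.*

*Proof.* We have $\mathcal L_k=\mathbb F_p$. Parts (1) and (2) follow from (3.1), since Tor-amplitude can be checked modulo the nilpotent element $t$.

For (3), Lemma 2.1 lets us write the test quotient as $\bar V$ with $V$ a valuation ring. Extend $V$ to a valuation ring $V^+$ of an algebraic closure of its fraction field.

There are a perfect valuation ring $P$ of characteristic $p$ and a nonzero $\tau\in P$ with $P/\tau^2\cong V^+/t^2$ and $\tau\mapsto t$. In characteristic $p$, take $P=V^+$. Otherwise take the tilt of the $p$-adic completion of $V^+$ [Sch, §3], and use $t^2\mid p$. Since $L_{P/\mathbb F_p}=0$, we get $L_{(P/\tau)/\mathbb F_p}=(\tau)/(\tau^2)[1]$. Hence $\mathcal L_{V^+/t^2}=0$.

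Now (3.1) gives
$$\mathcal L_{\bar V}\otimes^L_{V/t}V^+/t\simeq\bigl(L_{V^+/V}\otimes^L_{V^+}V^+/t\bigr)[-1].$$
For any extension of valuation rings, the cotangent complex has $H_i=0$ for $i>1$ and torsion-free $H_1$ [GR, Theorem 6.5.8]. So $L_{V^+/V}$ has Tor-amplitude in $[0,1]$. The displayed complex is thus connective and of Tor-amplitude at most zero, that is, flat. Conclude by faithful flatness of $V\to V^+$. ∎

Let $A$ be a $t$-torsion-free $\Lambda$-algebra and $R$ an $\bar A$-algebra. Choose a surjection $P\to R$ from a polynomial $A$-algebra, possibly on infinitely many variables. Its kernel $J$ contains $t^2$. The associated *tube* is
$$Q=P[J/t^2]\subset P[1/t].$$
Since $JQ=t^2Q$, the map $\bar A\to\bar Q$ factors as
$$\bar A\to R\to\bar Q.\tag{3.2}$$

**Lemma 3.2.** *If $A$ and $R$ are absolutely smooth, then $\bar Q$ is a filtered colimit of polynomial $R$-algebras. In particular, $Q$ is absolutely smooth. If moreover $P$ is noetherian, then $\operatorname{Spec}\bar Q$ is a vector bundle over $\operatorname{Spec}R$.*

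*Proof.* By Lemma 3.1(2) and transitivity, $L_{R/\bar P}=\bar N[1]$ for a flat $R$-module $\bar N$. Thus $L_{R/P}=N[1]$, where $N=J/J^2$ sits in an exact sequence
$$0\to Re\to N\to\bar N\to0.$$
Here $e$ is the class of $t^2$, and $Re$ is free of rank one. In particular $N$ is flat.

It follows that $\operatorname{Sym}^nN\cong J^n/J^{n+1}$. We recall Quillen's argument. Resolve $(P,J)$ by simplicial pairs $(P_\bullet,J_\bullet)$ of polynomial rings and ideals generated by variables. Then $J_\bullet^n/J_\bullet^{n+1}$ computes the derived symmetric power of $N$, which is discrete by flatness. By induction, $P_\bullet/J_\bullet^n$ is discrete. Its $\pi_0$ is $P/J^n$, and the claim follows.

Since $Q=\bigcup_n t^{-2n}J^n$, we obtain
$$\bar Q=Q/JQ=\operatorname{Sym}_R(N)/(e-1).$$
By Lazard's theorem, $\bar N$ is a filtered colimit of finite free modules. The extension splits over each of them, which proves the first assertion. If $P$ is noetherian, then $\bar N$ is finite projective and $\bar Q\cong\operatorname{Sym}_R\bar N$. ∎

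## 4. The rigidity theorem

**Theorem 4.1.** *Let $F$ be a bounded, $\mathbb A^1$-invariant sheaf over $k$. Let $K$ be the sheafification of the presheaf $B\mapsto F(\bar B)$ over $\Lambda$. Then*
$$F(\bar A)\longrightarrow K(A)$$
*is an equivalence for every absolutely smooth $\Lambda$-algebra $A$.*

*Proof.* Put $D(B)=\operatorname{fib}(F(\bar B)\to K(B))$. The presheaves $K$ and $D$ are bounded by Lemma 2.2(1), and $D$ vanishes on test rings. Suppose that the theorem fails. Let $n$ be the largest integer such that $\pi_nD$ is nonzero on some absolutely smooth algebra.

**Claim.** *Let $A$ be absolutely smooth and $0\ne\alpha\in\pi_nD(A)$. There is a test quotient $R$ over $\bar A$, with tube $Q$, such that $\alpha$ has nonzero image in $\pi_nD(Q)$.*

Let $q^*$ be the functor from presheaves over $\bar A$ to presheaves over $A$ given by $(q^*H)(B)=H(\bar B)$. Its right adjoint is given on finitely presented $\bar A$-algebras by
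$$(q_*K)(R)=K(Y_R),\qquad Y_R(B)=\operatorname{Hom}_{\bar A}(R,\bar B).$$
The functor $q^*$ preserves presheaves with zero stalks, so $q_*$ preserves sheaves. By Lemma 2.2(2),
$$E=\operatorname{fib}(F\to q_*K)$$
is therefore a sheaf over $\bar A$. The counit gives natural maps $E(\bar B)\to D(B)$. For $B=A$ this map is an equivalence, because $Y_{\bar A}$ is the final object.

Let $P\to R$ be a polynomial presentation of an $\bar A$-algebra, with tube $Q$. Let $Q^m$ be the tube of $P^{\otimes_A(m+1)}\to R$. It is a polynomial $Q$-algebra on the elements $(x^{(a)}-x^{(0)})/t^2$, where $x$ runs through the variables of $P$ and $1\le a\le m$. The maps $R\to\bar Q^m$ are compatible with the cosimplicial structure. We show that they induce an equivalence
$$(q_*K)(R)\simeq\operatorname{Tot}K(Q^\bullet).\tag{4.1}$$

Since $K$ is bounded, both sides commute with filtered colimits of presentations. So we may assume that $P=A[x_1,\dots,x_r]$ and $J=(t^2,f_1,\dots,f_s)$. Put
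$$Q'=A[x,y]/(f_l-t^2y_l)_{1\le l\le s}.$$
The group $\mathbb G_a^r$ acts on $\operatorname{Spec}Q'$ by
$$x\mapsto x+t^2z,\qquad y_l\mapsto y_l+\frac{f_l(x+t^2z)-f_l(x)}{t^2}.$$
On $t$-torsion-free rings this action is free, with quotient $Y_R$. Moreover $Q$ is the quotient of $Q'$ by its $t$-torsion, and $K$ inverts this quotient, which is the blow-up of $(t)$. The same holds after adjoining variables. Thus (2.1) gives (4.1).

Now let $R$ be a test quotient. By Lemmas 3.1 and 3.2, each $Q^m$ is absolutely smooth, and each $\bar Q^m$ is a filtered colimit of polynomial $R$-algebras. So $F(R)\simeq F(\bar Q^m)$. Together with (4.1), this gives
$$E(R)\simeq\operatorname{Tot}D(Q^\bullet).$$
Every $D(Q^m)$ is $n$-truncated, by the choice of $n$. Hence $E(R)$ is $n$-truncated, and $\pi_nE(R)\to\pi_nD(Q)$ is injective.

By Lemma 2.2(1), the class $\alpha\in\pi_nE(\bar A)$ is nonzero in some $\pi_nE(R)$. By naturality, its further image in $\pi_nD(Q)$ is the image of $\alpha$ under $A\to Q$. This proves the claim.

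Since $Q$ is absolutely smooth, we can apply the claim repeatedly. We obtain maps $A=A_0\to A_1\to\cdots$ along which $\alpha$ stays nonzero. Presheaves preserve filtered colimits, so $D(A_\infty)\neq0$ for $A_\infty=\operatorname{colim}A_m$.

By (3.2), each map $\bar A_m\to\bar A_{m+1}$ factors through a test quotient. So $\bar A_\infty$ is a filtered colimit of test quotients. By Lemma 2.1(3), the henselization $V$ of $A_\infty$ along $t$ is a test ring.

We have $\bar V=\bar A_\infty$. Also $K(V)=K(A_\infty)$, because $K$ satisfies Nisnevich excision and vanishes where $t$ is invertible. Hence $D(A_\infty)=D(V)=0$, a contradiction. ∎

**Corollary 4.2.** *The sheaf $K$ is $\mathbb A^1$-invariant.*

*Proof.* The map of sheaves $K\to K(-[x])$ is an equivalence on each test ring $V$, by Theorem 4.1 for $V$ and $V[x]$. ∎

## 5. The punctured neighbourhood as a sphere spectrum

In this section presheaves are over $\Lambda$ unless stated otherwise. Call a presheaf *local* if it is an $\mathbb A^1$-invariant sheaf, and let $L$ be the corresponding localization. By Corollary 2.4, local presheaves are closed under filtered colimits. So $L$ is the sequential colimit of alternating applications of sheafification and of
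$$\operatorname{Sing}F(B)=|F(B[\Delta^\bullet])|.$$
The $L$-equivalences are stable under smash products.

Put $T=\Sigma^\infty(\mathbb P^1,\infty)$, with smash powers $T^m$. The functor $\Omega_T$ preserves local presheaves and their filtered colimits. Define
$$\Phi_1F(B)=F(B[1/t]),\qquad \Phi_2F(B)=F(\bar B).$$
Both functors preserve colimits and smash products, and both receive a natural map from the identity.

**Lemma 5.1.** *Let $\Phi$ be $\Phi_1$ or $\Phi_2$. Then $\Phi$ sends ordinary motivic equivalences (for the Nisnevich topology and $\mathbb A^1$) to $L$-equivalences. Moreover $T^m\to\Phi T^m$ is an $L$-equivalence.*

*Proof.* For a test ring $V$, both $V[1/t]$ and $\bar V$ are henselian local. So $\Phi$ sends Nisnevich equivalences to equivalences on stalks. Also $\Phi(Y\times\mathbb A^1)=\Phi Y\times\Phi\mathbb A^1$, and $\Phi\mathbb A^1$ is $\mathbb A^1$-contractible by scalar multiplication. This proves the first assertion.

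For the second, it suffices to treat $\mathbb P^1\to\Phi\mathbb P^1$. For $\Phi_1$, this map is bijective on stalks by Lemma 2.1(2).

For $\Phi_2$, the standard cover of $\mathbb P^1$ reduces us to $\mathbb G_m\to\Phi_2\mathbb G_m$. This map factors through
$$U(B)=\{b\in B:\bar b\in\bar B^\times\}.$$
The map $\mathbb G_m\to U$ is bijective on stalks. On stalks, $U\to\Phi_2\mathbb G_m$ is the quotient by the free action $b\mapsto b+t^2z$. It is therefore an $L$-equivalence by (2.1). ∎

For a $\Lambda$-algebra $B$ of finite type, let $i$ and $j$ be the inclusions of $\operatorname{Spec}B/t$ and $\operatorname{Spec}B[1/t]$. For $n\geq0$, put
$$G_n(B)=\Gamma(\operatorname{Spec}B/t,\ \Sigma^{2n,n}i^*j_*\mathbf 1).$$

**Proposition 5.2.** *There is an equivalence $G_n\simeq\operatorname{colim}_m\Omega_T^mLT^{n+m}$.*

*Proof.* Let $S_n(B)=\Gamma(\operatorname{Spec}B,\Sigma^{2n,n}\mathbf 1)$. These presheaves form a $T$-$\Omega$-spectrum $S$.

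The unit $(T^n)_n\to S$ is an ordinary stable motivic equivalence. Indeed, restriction to smooth $B$-algebras commutes with motivic localization, with $\Omega_T$ and with colimits. After this restriction, the assertion is the definition of the sphere in $\mathrm{SH}(B)$.

Let $\Phi$ be $\Phi_1$ or $\Phi_2$. It acts levelwise on $T$-prespectra, using the map $T\to\Phi T$. Stable motivic equivalences are generated, as a strongly saturated class, by levelwise motivic equivalences and by maps that are equivalences in all large levels. By Lemma 5.1, $\Phi$ sends them to stable $L$-equivalences. Hence both maps
$$(T^n)_n\to(\Phi T^n)_n\to\Phi S$$
are stable $L$-equivalences. It follows that $S\to\Phi S$ is one too.

By localization and nil-invariance,
$$G=\Phi_1S\sqcup_S\Phi_2S.$$
Thus $(T^n)_n\to G$ is a stable $L$-equivalence.

The pushout formula also shows that $G$ is an $\Omega$-spectrum of $\mathbb A^1$-invariant Nisnevich sheaves. Each $G_n$ vanishes where $t$ is invertible, and it inverts admissible blow-ups by proper base change. So $G$ is an $\Omega$-spectrum of local presheaves. It is therefore the stable $L$-localization of $(T^n)_n$, which is given by the stated colimit. ∎

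Theorem 4.1 needs bounded sheaves. The next proposition provides them.

**Proposition 5.3.** *Let $M=LT^m$. Then $M_{\le n}$ is local for every $n$.*

*Proof.* Call a presheaf $F$ *overconvergent* if $F(V)\simeq F(V[1/a])$ whenever $V$ is a test ring and all powers of $a\in V$ divide $t$. By Lemma 2.1(2), this condition concerns only stalks.

We first show that an overconvergent sheaf satisfies
$$F(V[x_1,\dots,x_r])\simeq F(V[1/a][x_1,\dots,x_r])\tag{5.1}$$
for such $V$ and $a$. The ring $V[x_1,\dots,x_r]$ is a filtered union of $\Lambda$-subalgebras $B$, each generated by $a$, all the elements $t/a^l$, and finitely many further elements. Each $B[1/t]$ is finitely generated. Over $B$, the presheaf
$$C\mapsto\operatorname{cofib}(F(C)\to F(C[1/a]))$$
is analytic and has zero stalks. It vanishes on $B$ by Lemma 2.3(1), which proves (5.1).

By (5.1), $\operatorname{Sing}$ sends overconvergent sheaves to overconvergent presheaves. Hence $L$ preserves overconvergence. Now $\Phi_1T^m$ is overconvergent, and $M\simeq L\Phi_1T^m$ by Lemma 5.1. So $M$ is overconvergent, and so is $M_{>n}=\operatorname{fib}(M\to M_{\le n})$.

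Let $V$ be a test ring, and let $V'$ be its localization at the prime $\sqrt{tV}$. If $a\notin\sqrt{tV}$, then all powers of $a$ divide $t$. So $V'$ is a test ring with $\dim V'/t=0$, and (5.1) gives
$$M_{>n}(V[x])\simeq M_{>n}(V'[x]).$$
The stalks of $M_{>n}$ are $(n+1)$-connective. By Lemma 2.3(2), the displayed spectrum is $n$-connective.

For a sheaf $F$, define a sheaf $NF$ by the splitting $F(B[x])=F(B)\oplus NF(B)$. Since $NM=0$, we have
$$NM_{\le n}(V)\simeq\Sigma NM_{>n}(V).$$
The left side is $n$-truncated and the right side is $(n+1)$-connective. So both vanish, and $NM_{\le n}=0$. ∎

**Theorem 5.4.** *Let $B\to B'$ be a map of absolutely smooth $\Lambda$-algebras of finite type. Suppose that, as a map of $k$-schemes, $\operatorname{Spec}\bar B'\to\operatorname{Spec}\bar B$ is a section of a vector bundle. Then $G_n(B)\to G_n(B')$ is an equivalence for all $n\ge0$.*

*Proof.* Let $\mathcal W$ be the class of such maps. Fix $M=LT^m$ and an integer $r$.

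Let $\rho^*$ be the functor from presheaves over $k$ to presheaves over $\Lambda$ given by $(\rho^*H)(B)=H(\bar B)$. Let $\rho_*$ be its right adjoint, and put
$$F=\rho_*M_{\le r},\qquad K=(\rho^*F)^\sharp.$$
As in §4, $F$ is a sheaf, and it is $r$-truncated. It is $\mathbb A^1$-invariant, because $M_{\le r}$ is so by Proposition 5.3 and $\rho^*\mathbb A^1$ is $\mathbb A^1$-contractible. By Theorem 4.1 and Corollary 4.2, $K$ is an $r$-truncated local presheaf that inverts $\mathcal W$.

We have $\Phi_2T^m=\rho^*T_k^m$, where $T_k$ is defined like $T$ but over $k$. By Lemma 5.1, $M\simeq L\rho^*T_k^m$. So
$$\rho^*T_k^m\to M_{\le r}$$
is the universal map to an $r$-truncated local presheaf. By adjunction it factors through $\rho^*F$, and hence through $K$. The universal property now shows that $M_{\le r}$ is a retract of $K$. Therefore $M_{\le r}$ inverts $\mathcal W$.

By Corollary 2.4, $M$ inverts $\mathcal W$. The class $\mathcal W$ is stable under adjoining a polynomial or Laurent variable. So the standard cover of $\mathbb P^1$ shows that every $\Omega_T^lM$ inverts $\mathcal W$. Proposition 5.2 completes the proof. ∎

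## 6. Proof of Theorem A

Call a regular closed immersion *pure* if its purity map for $\mathbf 1$ is an equivalence. We use three properties from [DJK, §§3.3, 4.3]. Purity maps are compatible with composition. They are compatible with Tor-independent base change. They are equivalences for smooth pairs over any base.

Suppose that $Z\subset X$ is cut out by a regular sequence, defining $g:X\to\mathbb A^d_{\mathbb Z}$. Let $j_0$ and $j$ be the inclusions of $\mathbb A^d\smallsetminus0$ and $X\smallsetminus Z$. By the last two properties and localization, $Z\subset X$ is pure if and only if the base change map
$$g^*j_{0*}\mathbf 1\to j_*\mathbf 1\tag{6.1}$$
is an equivalence. This can be checked after restriction to $Z$.

**Proposition 6.1.** *Let $A$ be a $t$-torsion-free $\Lambda$-algebra of finite type such that $A/t$ is smooth over $\mathbb F_p$. Then $\operatorname{Spec}A/t\subset\operatorname{Spec}A$ is pure.*

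*Proof.* For a $\Lambda$-algebra $B$ of finite type, let $g:\operatorname{Spec}B\to\mathbb A^1_{\mathbb Z}$ be given by $t$. Put
$$C_n(B)=\operatorname{cofib}\bigl(\Gamma(\operatorname{Spec}B/t,\Sigma^{2n,n}i^*g^*j_{0*}\mathbf 1)\to G_n(B)\bigr).$$
Smooth $A/t$-schemes lift Zariski locally to smooth $A$-algebras, and these satisfy the hypotheses of the proposition. By smooth base change, it therefore suffices to show that $C_n(A)=0$ for every such $A$ and every $n\ge0$.

The first term in $C_n(B)$ is the cohomology of $B/t$ with coefficients in a fixed spectrum over $\mathbb Z$. So $C_n$ inverts the maps of Theorem 5.4.

Let $A^\flat=(A/t)[t]$ be the polynomial ring, made into a $\Lambda$-algebra by $u\mapsto0$. Purity for smooth pairs over $\mathbb F_p$ gives $C_n(A^\flat)=0$.

Since $A/t$ is smooth over $\mathbb F_p$, the surjection $\bar A\to A/t$ has a ring section. By flatness over $k$, this section gives an isomorphism $A^\flat/t^2\cong\bar A$ of smooth $k$-algebras.

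Let $R=\bar A[u]$ be a polynomial ring, viewed as an algebra over $\bar\Lambda=k[u]$ through the new variable. Choose a surjection $\Lambda[x_1,\dots,x_r]\to R$, and let $Q$ be its tube. By Lemma 3.2, $Q$ is absolutely smooth of finite type, and $\operatorname{Spec}\bar Q$ is a vector bundle over $\operatorname{Spec}R$. We take the $x_l$ to map to generators of $\bar A$ over $k$. The conormal module $\bar N$ is then extended from $\bar A$, so $\operatorname{Spec}\bar Q$ is also a vector bundle over $\operatorname{Spec}\bar A$.

The identity of $\bar A$ and the isomorphism above extend to $\bar\Lambda$-algebra maps $R\to\bar A$ and $R\to A^\flat/t^2$. Lifting the images of the $x_l$ gives $\Lambda$-algebra maps
$$A\longleftarrow Q\longrightarrow A^\flat,$$
since both targets are $t$-torsion-free. Modulo $t^2$, both maps are sections of this vector bundle. Therefore
$$C_n(A)\simeq C_n(Q)\simeq C_n(A^\flat)=0.\qquad∎$$

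Call a regular local ring *pure* if the inclusion of its closed point is pure.

**Step 1: reduction to local rings.** Suppose that $\mathcal O_{X,z}$ and $\mathcal O_{Z,z}$ are pure for every $z\in Z$. Let $C$ be the cofibre of $\mathfrak p_i$. Localize at $z$, and let $\iota$ be the inclusion of the closed point. Compatibility with composition gives $\iota^!C=0$.

By induction on $\dim\mathcal O_{Z,z}$, the object $C$ vanishes on the punctured spectrum, and hence on $\operatorname{Spec}\mathcal O_{Z,z}$. By continuity, $C=0$. So it suffices to prove that all regular local rings are pure.

**Step 2: reduction to finite type.** Every regular local ring $R$ is a filtered colimit of regular local rings $R_\lambda$ essentially of finite type over $\mathbb Z$ [Po]. After localizing, we may assume that the maps are local.

A regular system of parameters $x_1,\dots,x_d$ of $R$ descends to some $R_\lambda$. There it is part of a regular system of parameters, since it is linearly independent in the cotangent space. By continuity, the map (6.1) for $R$ is the colimit of the pullbacks of the maps (6.1) for the $R_\lambda$. Applying Step 1 to $R_\lambda\to R_\lambda/(x_1,\dots,x_d)$, we may assume that $R$ is essentially of finite type over $\mathbb Z$.

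If its residue field has characteristic zero, purity follows from the case of smooth pairs over $\mathbb Q$. So let the residue characteristic be $p>0$. Let $g:X=\operatorname{Spec}R\to\mathbb A^d_{\mathbb Z}$ be given by a regular system of parameters, with $d\ge1$.

**Step 3: the case $p\in\mathfrak m^2$.** The blow-up of $\mathfrak m$ is the pullback along $g$ of the blow-up of the origin. By proper base change, (6.1) is the pushforward of the corresponding base change map for the complements of the exceptional divisors. So it suffices to show that the exceptional divisor over $X$ is pure.

Consider the chart $A=R[\mathfrak m/t]$, where $t$ is one of the parameters. The element $t$ is a nonzerodivisor, the ring $A/t$ is regular, and $p\in\mathfrak m^2A=t^2A$. Hence $A$ is a localization of an algebra as in Proposition 6.1. Thus $R$ is pure.

**Step 4: the case $p\notin\mathfrak m^2$.** Take $x_1=p$. For $e=2,3$, let $\phi_e:\mathbb A^d\to\mathbb A^d$ raise the first coordinate to the $e$-th power. Its pullback along $g$ is the spectrum of $R[y]/(y^e-p)$. This is a regular local ring with parameters $y,x_2,\dots,x_d$, and it is pure by Step 3.

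By proper base change, the map
$$g^*j_{0*}j_0^*E\to j_*j^*g^*E$$
is therefore an equivalence for $E=\phi_{e*}\mathbf 1$. It remains to show that $\mathbf 1$ is a retract of $\phi_{2*}\mathbf 1\oplus\phi_{3*}\mathbf 1$ in $\mathrm{SH}(\mathbb A^d_{\mathbb Z})$.

Let $s$ be the first coordinate of $\mathbb A^d$. Over $\mathbb A^d$, the pointed endomorphism $f_e(y)=y^e-s$ of $\mathbb P^1$ factors, up to homotopy, as
$$\mathbb P^1/\infty\to\mathbb P^1/(\mathbb P^1\smallsetminus\{y^e=s\})\to\mathbb P^1/(\mathbb P^1\smallsetminus0)\simeq\mathbb P^1/\infty.$$
By excision, localization and smooth purity for $\mathbb A^1$, the middle term stabilizes to $\Sigma^{2,1}\phi_{e*}\mathbf 1$. So the endomorphism $f_3-f_2$ of $\mathbf 1$ factors through $\phi_{2*}\mathbf 1\oplus\phi_{3*}\mathbf 1$.

The map $f_e$ is $\mathbb A^1$-homotopic to $y^e$. Over any field its class is $\sum_{l=0}^{e-1}\langle(-1)^l\rangle$ [Mo]. So $f_3-f_2$ restricts to $1$ at every residue field, and it is therefore invertible. This proves Theorem A. ∎

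## 7. Consequences

**Proof of Corollary B.** Factor $f$ as a closed immersion followed by a smooth morphism. It suffices to treat the closed immersion $i$. The purity map for $E$ is the composite
$$\Sigma^{-N}i^*E\to i^!\mathbf 1\otimes i^*E\to i^!E.$$
The first map is an equivalence by Theorem A. The second is an equivalence for dualizable $E$, and both of its sides preserve colimits.

The spectrum $\mathrm{MGL}$ is cellular. So is Spitzweck's spectrum $H\mathbb Z$, since $H\mathbb Z\simeq\mathrm{MGL}/(a_1,a_2,\dots)$ over every base [BH]. ∎

In particular, absolute purity for $\mathrm{KQ}$ is an instance of Corollary B, by the cellularity theorem of Kumar and Röndigs.

**Proof of Corollary C.** By definition, $\mathrm{CH}^n_Z(X)$ is the cokernel of
$$\operatorname{div}:\bigoplus_{y\in X^{(n-1)}\cap Z}\kappa(y)^\times\to\bigoplus_{x\in X^{(n)}\cap Z}\mathbb Z.$$
By Corollary B, the coniveau spectral sequence takes the form
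$$E_1^{a,b}=\bigoplus_{x\in X^{(a)}\cap Z}H^{b-a,n-a}(\kappa(x),\mathbb Z)\ \Longrightarrow\ H_Z^{a+b,n}(X,\mathbb Z).$$
These terms vanish if $a>n$ or $b>n$. So $H_Z^{2n,n}(X,\mathbb Z)$ is the cokernel of $d_1:E_1^{n-1,n}\to E_1^{n,n}$. This map has the same source and target as $\operatorname{div}$.

The target is torsion-free, so we may identify $d_1$ rationally. We use the multiplicative Chern character $\mathrm{KGL}_{\mathbb Q}\simeq\bigoplus_m\Sigma^{2m,m}H\mathbb Q$ [CD, Sp]. It sends the class of $\kappa(x)$ in $K$-theory with support at $x$ to the fundamental class of $x$, because both are pulled back from the origin of affine space.

The group $E_1^{n-1,n}$ is generated by products of such classes with units of the local rings. So Quillen's computation of the corresponding differential in $K$-theory [Qu, §7.5] gives $d_1=\pm\operatorname{div}$. Products and pullbacks are now those of motivic cohomology with supports.

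Suppose that $Y\subset X$ is closed of codimension at least $c$. By the above, the Chern character of a perfect complex supported on $Y$ vanishes in weights below $c$. In weight $c$ it is the cycle of Euler characteristics at the codimension $c$ points. Applying this to $\mathcal O_Z$, $\mathcal O_W$ and $\mathcal O_Z\otimes^L\mathcal O_W$ gives Serre's formula. ∎

**Remark 7.1.** Theorem A also reproves the integral Hopkins–Morel isomorphism of [BH] from its characteristic zero case [Ho]. The idea of passing through a discrete valuation ring is that of Frankland and Spitzweck [FS].

Let $i$ be the closed point of $\operatorname{Spec}\mathbb Z_{(p)}$. Spitzweck's equivalence $i^!H\mathbb Z\simeq\Sigma^{-2,-1}H\mathbb Z$ [Sp] identifies the purity map for $H\mathbb Z$ with an integer. This integer is $\pm1$, because the fundamental class is the boundary of $p$, which generates $\mathbb Q^\times/\mathbb Z_{(p)}^\times$.

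By Theorem A, the cellular spectrum $\mathrm{MGL}/(a_1,a_2,\dots)$ is also pure for $i$. So the cofibre $C$ of its map to $H\mathbb Z$ is pure for $i$. Since $C$ vanishes over $\mathbb Q$, both maps
$$\Sigma^{-2,-1}i^*C\to i^!C\to i^*C$$
are equivalences. Their composite is the Euler class of a trivial line bundle, which is zero. Hence $C$ vanishes over every $\mathbb F_p$, and so over $\mathbb Z$.

## References

[AS] A. Abbes, T. Saito, *Ramification of local fields with imperfect residue fields*, Amer. J. Math. 124 (2002).

[Ay] J. Ayoub, *Motifs des variétés analytiques rigides*, Mém. Soc. Math. Fr. 140–141 (2015).

[AGV] J. Ayoub, M. Gallauer, A. Vezzani, *The six-functor formalism for rigid analytic motives*, Forum Math. Sigma 10 (2022).

[BH] T. Bachmann, M. J. Hopkins, *Motivic Eilenberg–Mac Lane spaces at the characteristic*, arXiv:2611.02320.

[CHN] B. Calmès, Y. Harpaz, D. Nardin, *A motivic spectrum representing hermitian K-theory*, preprint, 2024.

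[ČS] K. Česnavičius, P. Scholze, *Purity for flat cohomology*, Ann. of Math. 199 (2024).

[CD] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

[CM] D. Clausen, A. Mathew, *Hyperdescent and étale K-theory*, Invent. Math. 225 (2021).

[Dé] F. Déglise, *Orientation theory in arithmetic geometry*, in *K-Theory* (Mumbai, 2016), 2018.

[DFJK] F. Déglise, J. Fasel, F. Jin, A. A. Khan, *On the rational motivic homotopy category*, arXiv:2005.10147.

[DJK] F. Déglise, F. Jin, A. A. Khan, *Fundamental classes in motivic homotopy theory*, J. Eur. Math. Soc. 23 (2021).

[De] P. Deligne, *Les corps locaux de caractéristique p, limites de corps locaux de caractéristique 0*, in *Représentations des groupes réductifs sur un corps local*, Hermann, 1984.

[FS] M. Frankland, M. Spitzweck, *Towards the dual motivic Steenrod algebra in positive characteristic*, arXiv:1711.05230.

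[Fu] K. Fujiwara, *A proof of the absolute purity conjecture (after Gabber)*, Adv. Stud. Pure Math. 36 (2002).

[Ga] O. Gabber, *K-theory of Henselian local rings and Henselian pairs*, Contemp. Math. 126 (1992).

[GR] O. Gabber, L. Ramero, *Almost ring theory*, Lecture Notes in Math. 1800, 2003.

[GS] H. Gillet, C. Soulé, *Intersection theory using Adams operations*, Invent. Math. 90 (1987).

[Ho] M. Hoyois, *From algebraic cobordism to motivic cohomology*, J. Reine Angew. Math. 702 (2015).

[Jin] Jin, *Motivic absolute purity away from the characteristic*, arXiv:2611.41079.

[KR] K. A. Kumar, O. Röndigs, *A cellular absolute motivic ring spectrum representing Hermitian K-theory*, arXiv preprint, 2024.

[Mo] F. Morel, *$\mathbb A^1$-algebraic topology over a field*, Lecture Notes in Math. 2052, 2012.

[Po] D. Popescu, *On a question of Swan*, with an appendix by K. Česnavičius, Algebr. Geom. 6 (2019).

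[Qu] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341, 1973.

[Rö] O. Röndigs, *The zeroth stable homotopy groups of motivic spheres over the integers*, arXiv:2610.03069.

[Sa] T. Saito, *Frobenius–Witt differentials and regularity*, Algebra Number Theory 16 (2022).

[Sch] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).

[Sp] M. Spitzweck, *A commutative $\mathbb P^1$-spectrum representing motivic cohomology over Dedekind domains*, Mém. Soc. Math. Fr. 157 (2018).

[Ve] A. Vezzani, *A motivic version of the theorem of Fontaine and Wintenberger*, Compos. Math. 155 (2019).
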